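\documentclass[12pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cG}{\mathcal G}
\newcommand{\cD}{\mathcal D}
\newcommand{\cU}{\mathcal U}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fp}{\mathfrak p}
\newcommand{\be}{\mathbf e}
\newcommand{\Lex}{L^{\rm ex}}
\newcommand{\av}[1]{\langle #1\rangle}

\title{Critical fluctuations in reaction-diffusion processes:\\ all reaction strengths and all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
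\maketitle

\begin{abstract}
We study Glauber + Kawasaki dynamics on the torus of side $n$ at the point where its reaction term degenerates. Dagallier and Landim proved that, in dimension one and for a weak reaction, the rescaled magnetisation converges to the solution of a cubic SDE.

We prove this convergence for every reaction strength and in every dimension, with no log-Sobolev assumption and in the Skorohod topology. Arbitrary initial laws are covered, including the stationary state, and the other modes are shown to be Gaussian. In dimensions $d\le3$ the limit is the one predicted by the hydrodynamic equation. For $d\ge4$ this prediction fails: the critical point moves by an explicit amount of order $n^{-2}$.

The proof closes the equation for the magnetisation by adding a polynomial corrector, which is controlled through correlation estimates.
\end{abstract}

\setcounter{tocdepth}{1}
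\tableofcontents

\section{Introduction}

At a critical point the order parameter of a particle system relaxes much more slowly than other observables, and its fluctuations cease to be Gaussian. One expects the fast observables to average out and leave a closed non-linear equation. For interactions of mean-field type this was proved by Dawson \cite{Daw} and by Comets and Eisele \cite{CE}. For Kac interactions the limit is a stochastic PDE \cite{BPRS,MW,GMW}. In these models the long range of the interaction does most of the averaging.

A short-range model in which the question can be asked is the Glauber + Kawasaki dynamics of De Masi, Ferrari and Lebowitz \cite{DFL}, where spins flip at local rates and are stirred at rate $n^2$. Its Gaussian fluctuations were studied in \cite{DFL} and, by the relative entropy method of \cite{JM}, in \cite{GJMM}. The critical case is due to Dagallier and Landim \cite{DL}. They work in dimension one, from initial laws of relative entropy $O(\sqrt n)$, and show that the magnetisation converges in $L^p([0,T])$, $p<4/3$, to the solution of a cubic SDE. Their theorem requires the reaction strength $a$ to be small, or else a conjectural log-Sobolev inequality. Cardoso, Landim and Tsunoda \cite{CLT} then obtained the stationary fluctuations, again for $d=1$ and small $a$. For $d\ge2$ and small $a$, an extension is outlined in \cite[Section 2.4]{DL} under an additional acceleration of the stirring, whose removal is left open there.

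\medskip
In this article we remove these restrictions. Theorem \ref{thm:main} gives convergence in the Skorohod topology in every dimension, for local spin-flip symmetric rates of any strength, with diffusive stirring. It also describes the limit from arbitrary initial laws, in which case the diffusion may come down from infinity. Theorem \ref{thm:fast} treats the fast modes in the same generality.

Dimension four turns out to be a threshold. For $d\ge3$, short-range correlations add a term of order $n^{-2}$ to the linear part of the drift, while the critical window has width $n^{-d/2}$. The correction is thus invisible for $d=3$, changes the limit for $d=4$, and must be compensated exactly for $d\ge5$. Shifts of the same order are known for the contact process with rapid stirring \cite{Kon,BM}.

\medskip
We do not compare the dynamics with a reference measure. Instead we expand observables in products of spins, as in the correlation function method of \cite{DFL,FPSV}, and correct the magnetisation in the spirit of perturbed test functions \cite{PSV}. The corrector is a finite Neumann series. At each step the Glauber generator either raises the degree of a monomial, or produces a term which stirring makes small. We show beforehand that each unit of degree gains a fixed power of $n$. Every step therefore gains a power of $n$, and the size of the reaction only affects constants.

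\medskip
Section \ref{sec:model} contains the model, the results and the definition of the corrector. Section \ref{sec:poly} gathers estimates on polynomial observables. A priori bounds on correlations are proven in Section \ref{sec:apriori} and sharpened in Section \ref{sec:dec}. The two theorems are proven in Sections \ref{sec:proof} and \ref{sec:fast}, and the shift of the critical point is computed in Appendix \ref{app}.

\section{Model and results}\label{sec:model}

\subsection{A reaction-diffusion model}

Fix $d\ge1$. Let $\T_n^d=(\Z/n\Z)^d$ and $N=n^d$, and let $\nu$ be the uniform measure on $\Omega_n=\{-1,1\}^{\T_n^d}$. For a function $f$ on $\Omega_n$, let $\nabla_bf$ be its increment when the spins on the nearest-neighbour bond $b$ are exchanged, $\nabla_xf$ its increment when the spin at $x$ is flipped, and $\tau_xf$ its translate by $x$. We write
\[
\sigma_A=\prod_{x\in A}\sigma_x,\qquad f=\sum_A\hat f(A)\sigma_A,\qquad \bar f=\frac1N\sum_x\tau_xf,\qquad m=\frac1N\sum_x\sigma_x .
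\]
Fix a box $\Lambda\ne\{0\}$ centred at the origin and put $R=|\Lambda|+1\ge4$. Let $c_n\ge0$ be a function of the spins in $\Lambda$ with $c_n(-\sigma)=c_n(\sigma)$. The process $(\sigma(t))_{t\ge0}$ has generator
\[
L_n=n^2\Lex+L^G,\qquad \Lex f=\sum_b\nabla_bf,\qquad L^Gf=\sum_x(\tau_xc_n)\nabla_xf .
\]
We abbreviate $f(\sigma(t))$ to $f[t]$. Set
\[
\phi_n=-2\sigma_0c_n,\qquad F_n(u)=\sum_{B\subset\Lambda}\hat\phi_n(B)u^{|B|}.
\]
Only sets of odd cardinality contribute. The polynomial $F_n$ is the reaction term of the hydrodynamic equation $\partial_tu=\Delta u+F_n(u)$.

\begin{assumption}[Criticality]\label{ass}
The rates $c_n$ converge to rates $c$ whose reaction term $F$ is negative on $(0,1]$ and satisfies $F(u)=-\beta u^3+O(u^5)$ with $\beta>0$. Moreover $F_n'(0)=O(n^{-1/2})$.
\end{assumption}

The main example, with $a>0$, $\gamma\in[0,1]$ and $(\be_i)$ the canonical basis, is
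\begin{equation}\label{eq:DFL}
c^\gamma=\frac ad\sum_{i=1}^d\big[1-\gamma\sigma_0(\sigma_{\be_i}+\sigma_{-\be_i})+\gamma^2\sigma_{\be_i}\sigma_{-\be_i}\big].
\end{equation}
Its reaction term is $a[(4\gamma-2)u-2\gamma^2u^3]$, which is critical at $\gamma=1/2$. For $d=1$ this is the model of \cite{DL,CLT}.

The magnetisation has drift $L_nm=\bar\phi_n$ and noise of variance of order $1/N$ per unit time. A cubic drift balances this noise when $m\approx N^{-1/4}$ and $t\approx\sqrt N$. We therefore set
\[
Y^n_t=N^{1/4}m[\sqrt N\,t],\qquad y^n_t(H)=\frac1{\sqrt N}\sum_xH(x/n)\,\sigma_x[\sqrt N\,t],\quad H\in C^\infty(\T^d).
\]

\subsection{Results}

The linear part of the limiting drift is governed by a renormalised version $b_n$ of $F_n'(0)$. It is an explicit polynomial in the rates, defined in \eqref{eq:bn} below. Put $\epsilon_n=n^{-1}$ if $d=1$, $\epsilon_n=n^{-2}\log n$ if $d=2$, and $\epsilon_n=n^{-2}$ if $d\ge3$.

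\begin{proposition}\label{prop:bn}
Uniformly over bounded rates, $b_n=F_n'(0)+O(\epsilon_n)$. If $d\ge3$ and $c_n\to c$, then
\[
b_n=F_n'(0)+\mathfrak c\,n^{-2}+o(n^{-2}),
\]
with the constant $\mathfrak c$ given by \eqref{eq:c}.
\end{proposition}

In particular, the last condition of Assumption \ref{ass} is automatic when $\sqrt N b_n$ is bounded. Let $D=4\nu(c)$ and consider
\begin{equation}\label{eq:SDE}
dY_t=(\lambda Y_t-\beta Y_t^3)\,dt+\sqrt D\,dB_t .
\end{equation}
This equation has a unique solution for every initial value $Y_{0+}\in[-\infty,\infty]$, see Lemma \ref{lem:ode}. Let $\Q_\alpha$ be its law when the initial value has law $\alpha$ and is independent of $B$. Denote by $\mu_n$ the law of $\sigma(0)$, and put $s_n=2n^{1/6}/\sqrt N$, which tends to $0$.

\begin{theorem}\label{thm:main}
Let $d\ge1$. Suppose that Assumption \ref{ass} holds and that $\sqrt N\,b_n\to\lambda\in\R$.
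\begin{itemize}
\item[(i)] If the relative entropy $H(\mu_n|\nu)$ is $O(\sqrt N)$ and the law of $Y^n_0$ converges to a probability measure $\alpha$ on $\R$, then $Y^n$ converges in law to $\Q_\alpha$ in the Skorohod space $D([0,\infty),\R)$.
\item[(ii)] Let $\mu_n$ be arbitrary. Along any subsequence on which the law of $Y^n_{s_n}$ converges to some $\alpha$ in the compact space $[-\infty,\infty]$, the process $Y^n$ converges in law to $\Q_\alpha$ in $D((0,\infty),\R)$.
\item[(iii)] If $\mu_n$ is invariant, then $Y^n$ converges in law in $D([0,\infty),\R)$ to the stationary solution of \eqref{eq:SDE}. Its marginal has density proportional to $\exp\{(\lambda y^2-\beta y^4/2)/D\}$.
\item[(iv)] For arbitrary $\mu_n$, smooth $H$ and $T>0$, the difference $N^{-1/4}y^n_t(H)-Y^n_t\int H$ tends to $0$ uniformly on $[s_n,T]$ in probability, and also in $L^1(d\mathbb P\otimes dt)$ on $[0,T]$.
\end{itemize}
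If instead $\sqrt N\,b_n\to-\infty$, then for arbitrary $\mu_n$ and $0<s<T$, $\sup_{[s,T]}|Y^n|\to0$ in probability.
\end{theorem}

\begin{theorem}\label{thm:fast}
Suppose that Assumption \ref{ass} holds and let $\mu_n$ be arbitrary. On positive times and smooth test functions of mean zero, $y^n$ converges in finite-dimensional distributions to the centred Gaussian field with
\[
\E[y_t(H)\,y_s(H')]=\mathbf 1_{t=s}\Big\{(H,H')+\frac D2\big(H,(-\Delta)^{-1}H'\big)\Big\}.
\]
In the setting of Theorem \ref{thm:main}(ii), the convergence is joint with that of $Y^n$, and the two limits are independent.
\end{theorem}

For the rates \eqref{eq:DFL} we have $\beta=a/2$ and $D=4a$. The magnetisation of \cite{DL} is $\mathcal Y^n=Y^n/2$, and for $\lambda=-2a\theta$ equation \eqref{eq:SDE} becomes
\begin{equation}\label{eq:SDEDL}
d\mathcal Y_t=-2a\theta\,\mathcal Y_t\,dt-2a\,\mathcal Y_t^3\,dt+\sqrt a\,dB_t .
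\end{equation}

\begin{corollary}\label{cor}
Consider the rates \eqref{eq:DFL} with any $a>0$, and let $\theta\in\R$. For $d\geq 3$, let $\kappa_d>0$ be given by \eqref{eq:kappa}. With $\gamma=\frac12(1-\theta/\sqrt N)$, the following holds in the sense of Theorem \ref{thm:main}.
\begin{itemize}
\item[(a)] If $d\le3$, then $\mathcal Y^n$ converges to the solution of \eqref{eq:SDEDL}.
\item[(b)] If $d=4$, it converges to the solution of \eqref{eq:SDEDL} with $\theta$ replaced by $\theta+a\kappa_4/2$.
\item[(c)] If $d\ge5$, it converges to $0$ at positive times.
\end{itemize}
In every dimension there is a sequence $\gamma_c(n)\to1/2$, independent of $\theta$, such that for $\gamma=\gamma_c(n)-\theta/(2\sqrt N)$ the limit is \eqref{eq:SDEDL}. For $d\ge3$,
\[
\gamma_c(n)=\frac12+\frac{a\kappa_d}{4n^2}+o(n^{-2}).
\]
\end{corollary}

\subsection{Closing equations: the corrected magnetisation}\label{sec:corr}

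Let $S_t=e^{tn^2\Lex}$. It preserves the degree $|A|$ of monomials and converges, as $t\to\infty$, to the projection
\[
\Pi f=\sum_k\pi_k(f)\,\Theta_k,\qquad \pi_k(f)=\sum_{|A|=k}\hat f(A),\qquad \Theta_k=\binom Nk^{-1}\sum_{|A|=k}\sigma_A .
\]
Each $\Theta_k$ is a polynomial in $m$. Indeed $m\Theta_k=(1-k/N)\Theta_{k+1}+(k/N)\Theta_{k-1}$, which gives by induction
\begin{equation}\label{eq:Theta}
|\Theta_k|\le C_k(|m|^k+N^{-k/2}),\qquad \Theta_k=m^k+O(|m|/N)\quad\text{for odd }k .
\end{equation}
Put $Q=1-\Pi$ and $G=\int_0^\infty S_tQ\,dt$, so that $n^2\Lex G=-Q$. With $J=15d^2R$, define
\begin{equation}\label{eq:bn}
f_0=\bar\phi_n,\qquad f_{j+1}=L^GGf_j,\qquad \Psi=\sum_{j<J}Gf_j,\qquad b_n=\sum_{j<J}\pi_1(f_j).
\end{equation}
Since $L_nGf_j=-f_j+\Pi f_j+f_{j+1}$, the sum telescopes:
\begin{equation}\label{eq:closed}
L_n(m+\Psi)=\sum_{j<J}\Pi f_j+f_J .
\end{equation}
The sum on the right is a function of $m$ alone. The work consists in showing that $\Psi$, its martingale and the time integral of $f_J$ are negligible.

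\subsection{Discussion and perspectives}

\paragraph{Earlier results.} For $d=1$, Corollary \ref{cor}(a) and Theorem \ref{thm:fast} contain the two main theorems of \cite{DL} and the fluctuation theorems of \cite{CLT}, now for all $a$. The log-Sobolev inequality conjectured in \cite{DL} is bypassed, and we do not prove it. The additional acceleration proposed there is unnecessary for $d\le3$. For $d\ge4$ it can be dropped only if the critical point is shifted.

\paragraph{Initial conditions.} In Theorem \ref{thm:main}(ii) we do not compute $\alpha$ from $\mu_n$ in general. For the rates \eqref{eq:DFL}, which are attractive, the configuration $\sigma\equiv1$ gives $\alpha=\delta_{+\infty}$. To see this, compare with the product measures of mean $yN^{-1/4}$, apply (i) and let $y\to\infty$.

\paragraph{Diverging reaction.} The rates are bounded throughout. The derivation of the $\Phi^4_d$ field, raised in \cite{CLT}, requires infinitely many slow modes and is not addressed here.

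\section{Estimates on polynomial observables}\label{sec:poly}

From now on $n$ is large. Constants $C$ may depend on $d$, $\Lambda$, the sequence of rates and the degrees involved, but not on $n$ or on the position of the sets. Assumption \ref{ass} is in force, except in Lemma \ref{lem:ex} and in the proof of Proposition \ref{prop:bn}.

An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has probability $O(n^{-p})$ for every $p$, uniformly over the initial configurations considered. Adapting a notation from \cite{EKY}, we write $X\prec X'$, or $X=O_\prec(X')$, if for every $\epsilon>0$ the bound $|X|\le n^\epsilon X'$ holds w.o.p., simultaneously for all values of the parameters. We put
\[
\ell=\log^2n,\qquad t_*=\log^5n .
\]

The norm $\|f\|=\sum_A|\hat f(A)|$ is submultiplicative, dominates the supremum norm, and is invariant under permutations of the sites. Let $\fg(f)=\sum_b\|\nabla_bf\|$. For $z\ne0$, let $\fp_z(f)$ be the sum of $|\hat f(A)|$ over the sets $A$ containing two points that differ by $z$.

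\subsection{The exclusion part}

By self-duality, $S_t\sigma_A=\sum_Bp_t(A,B)\sigma_B$, where $p_t(A,B)$ is the transition probability of the set-valued exclusion process $X_t$ with bond rate $n^2$. Let $p_t(x)$ be the one-particle kernel and
\[
u_t(x)=S_t\sigma_x=\sum_yp_t(x-y)\sigma_y .
\]
For $t\le1$ we have the classical bounds
\begin{equation}\label{eq:heat}
\begin{gathered}
p_t(x)\le p_t(0)\le C(1+n^2t)^{-d/2},\qquad \sum_x|x|\,p_t(x)\le Cn\sqrt t,\\
\|u_t(x+\be_i)-u_t(x)\|\le C(1+n^2t)^{-1/2}.
\end{gathered}
\end{equation}

\begin{lemma}\label{lem:ex}
Let $|A|=k$.
\begin{itemize}
\item[(i)] $p_t(A,B)\le C(Nt^{d/2})^{-k}$ for $t\le1$, and $\|S_tQ\sigma_A\|\le Ce^{-t}$ for all $t$.
\item[(ii)] Uniformly in $z$, $\fp_z(S_tQ\sigma_A)$ is at most $C(1+n^2t)^{-d/2}$ for $t\le1$ and at most $Ce^{-t}/N$ for $t\ge1$. Its integral over $t\ge0$ is thus at most $C\epsilon_n$.
\item[(iii)] $\int_0^\infty n^2\fg(S_t\sigma_A)^2dt\le C\log n$ and $\int_0^\infty\fg(S_t\sigma_A)\,dt\le Cn^{-1}\log n$.
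\item[(iv)] $\big\|S_t\sigma_A-\prod_{x\in A}u_t(x)\big\|\le C(1+n^2t)^{-1/2}\log n$ for $t\le1$.
\end{itemize}
\end{lemma}

\begin{proof}
We start from the usual comparison with independent walks \cite[Chapter VIII]{Lig}. If $\partial_tv=n^2\Delta v$, with $\Delta$ the discrete Laplacian, then
\begin{equation}\label{eq:comp}
\frac d{ds}\E_A\prod_{x\in X_s}v_{t-s}(x)=-n^2\,\E_A\sum_{b=\{x,y\}\subset X_s}\big(v_{t-s}(x)-v_{t-s}(y)\big)^2\prod_{z\in X_s\setminus b}v_{t-s}(z).
\end{equation}
Taking $v_0=\mathbf 1_U$ gives Liggett's inequality $\mathbb P_A(X_t\subset U)\le\prod_{x\in A}\sum_{y\in U}p_t(x-y)$.

(i) The choice $U=B$ gives the first bound. The law of $X_1$ therefore has bounded density with respect to the uniform law on $k$-sets. The spectral gap of the exclusion process equals that of one particle \cite{CLR}, which exceeds $1$. The second bound follows.

(ii) In the stirring construction, each pair of particles is itself an exclusion process. Applying Liggett's inequality to each pair, with $U=\{y,y+z\}$, and summing over $y$ gives
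\begin{equation}\label{eq:pair}
\fp_z(S_t\sigma_A)\le4\tbinom k2\,p_t(0).
\end{equation}
Also $\fp_z(\Theta_k)\le C/N$. This settles $t\le1$. For $t\ge1$ write $S_tQ=S_1S_{t-1}Q$ and use (i).

(iii) We bound the gradient by the entropy production, as is often done for random walks (see \cite{BDKY}). Write $q_t=p_t(A,\cdot)$, let $B^b$ be the image of $B$ under the exchange at $b$, and put $\mathcal E_t=\sum_{b,B}(\sqrt{q_t(B^b)}-\sqrt{q_t(B)})^2$. At most $2dk$ bonds change a given set $B$, so Cauchy--Schwarz gives
\[
\fg(S_t\sigma_A)^2=\Big(\sum_{b,B}|q_t(B^b)-q_t(B)|\Big)^2\le8dk\,\mathcal E_t .
\]
The entropy of $q_t$ increases at rate at least $2n^2\mathcal E_t$ and is at most $k\log N$. This proves the first bound. For the second, use Cauchy--Schwarz on $[0,\log n]$, and $\fg(S_t\sigma_A)=\fg(S_tQ\sigma_A)\le Ce^{-t}$ afterwards.

(iv) Apply \eqref{eq:comp} to $v=u$. By \eqref{eq:heat} and \eqref{eq:pair}, the norm in question is at most
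\[
C\int_0^t(1+n^2s)^{-1/2}\,\frac{n^2}{1+n^2(t-s)}\,ds .
\]
Splitting the integral at $t/2$ concludes the proof.
\end{proof}

\subsection{The Glauber part}

The action of $L^G$ on monomials is
\begin{equation}\label{eq:LG}
L^G\sigma_A=\sum_{x\in A}\sum_{B\subset\Lambda}\hat\phi_n(B)\,\sigma_{(A\setminus\{x\})\triangle(x+B)} .
\end{equation}
This polynomial has norm at most $C|A|$. Its monomials have degrees within $R$ of $|A|$ and of the same parity. Write $L^G\sigma_A=\cU\sigma_A+\cD\sigma_A$, where $\cU\sigma_A$ collects the monomials of degree larger than $|A|$, and extend $\cU$ and $\cD$ linearly.

\begin{lemma}\label{lem:G}
We have $\int_0^\infty\|\cU S_tQ\sigma_A\|\,dt\le C$ and $\int_0^\infty\|\cD S_tQ\sigma_A\|\,dt\le Cn^{-1/2}$.
\end{lemma}

\begin{proof}
The first bound follows from Lemma \ref{lem:ex}(i). Let $A^{x,y}$ be the image of $A$ under the transposition of $x$ and $y$, and set
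\[
\mathcal T\sigma_A=\sum_{y\in\Lambda}\hat\phi_n(\{y\})\sum_{x\in A}\big(\sigma_{A^{x,x+y}}-\sigma_A\big).
\]
If no two points of $A$ differ by an element of $\Lambda$, then only singletons $B$ contribute to $\cD\sigma_A$, and $\cD\sigma_A=|A|F_n'(0)\sigma_A+\mathcal T\sigma_A$. The coefficient of $\sigma_A$ in $\mathcal Tg$ is
\[
\sum_y\hat\phi_n(\{y\})\sum_{x\in A}\big(\hat g(A^{x,x-y})-\hat g(A)\big).
\]
Each of these transpositions is a product of boundedly many nearest-neighbour ones, so $\|\mathcal Tg\|\le C\fg(g)$. Hence, for $g$ of bounded degree,
\[
\|\cD g\|\le C\Big(|F_n'(0)|\,\|g\|+\fg(g)+\sum_{z\in\Lambda\setminus\{0\}}\fp_z(g)\Big).
\]
Now take $g=S_tQ\sigma_A$ and apply Lemma \ref{lem:ex}(i)--(iii).
\end{proof}

\subsection{Duhamel's formula}

For $H:\T_n^d\to\mathbb C$, let $\av f_H=N^{-1}\sum_xH(x)\tau_xf$. For $\xi\in\T_n^d$ we write $\av f_\xi$ when $H(x)=e^{2\pi i\xi\cdot x/n}$. Thus $\av f_0=\bar f$.

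\begin{lemma}\label{lem:Duh}
Let $f$ have bounded degree, $\|f\|\le1$, $|H|\le1$ and $0\le r\le t$. Then
\begin{equation}\label{eq:Duh}
\av f_H[t]=\av{S_rf}_H[t-r]+\int_0^r\av{L^GS_sf}_H[t-s]\,ds+M,
\end{equation}
where $M$ is the increment of a martingale over $[t-r,t]$, and
\[
\|M\|_{L^p}\le C_p\sqrt{(r+\log n)/N}\qquad\text{for all }p<\infty .
\]
Moreover $M\prec N^{-1/2}$, uniformly in $f$, in $r\le t_*$, in $t\le N$ and over the characters $H$. The same statements hold when $L^G=0$.
\end{lemma}

\begin{proof}
Apply Dynkin's formula to $s\mapsto\av{S_{t-s}f}_H[s]$, noting that both generators commute with translations. By linearity we may take $f=\sigma_A$. For $g=S_s\sigma_A$,
\[
|\nabla_x\av g_H|\le2|A|/N,\qquad |\nabla_b\av g_H|\le\fg(g)/N\le C/N .
\]
The jumps of the martingale are thus $O(1/N)$. By Lemma \ref{lem:ex}(iii), its predictable quadratic variation is at most
\[
\frac CN\int_0^r\big(1+n^2\fg(S_s\sigma_A)^2\big)ds\le\frac{C(r+\log n)}N .
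\]
The moment bound follows from Burkholder's inequality \cite{Bur}: $\|\sup|M|\|_{L^p}$ is bounded by $C_p$ times the sum of the $L^p$ norms of the largest jump and of the square root of the predictable variation.

For the uniform statement, take a union bound over $A$, over $\xi$, and over $r,t$ in a grid of mesh $(n^2N)^{-1}$. The number of jumps of $\sigma$ in each cell is $\prec1$, and $\|\partial_rS_r\sigma_A\|\le Cn^2$. So within a cell each of the other three terms of \eqref{eq:Duh} varies by $O_\prec(1/N)$.
\end{proof}

\section{A priori bounds}\label{sec:apriori}

\subsection{A Lyapunov function}

Let $h=n^{-1/2}$ and define
\[
V=\frac1N\sum_xu_h(x)^2=p_{2h}(0)+\sum_{z\ne0}p_{2h}(z)\,\bar\sigma_{\{0,z\}},\qquad \cG_K=\{V\le Kn^{-1/15}\}.
\]

\begin{lemma}\label{lem:V}
Fix $K\ge1$. From any initial configuration, w.o.p.\ $\sigma(t)\in\cG_1$ for all $t\in[n^{1/6},N]$. From a configuration in $\cG_K$, w.o.p.\ $\sigma(t)\in\cG_{K+1}$ for all $t\le N$.
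\end{lemma}

\begin{proof}
The polynomial $(F_n(u)-F_n'(0)u)/u^3$ converges uniformly on $[-1,1]$ to $F(u)/u^3$, which is negative. Hence there is $\beta_0>0$ such that
\begin{equation}\label{eq:diss}
uF_n(u)\le Cn^{-1/2}-\beta_0u^4,\qquad |u|\le1 .
\end{equation}

\emph{Step 1: the exclusion part and the martingale.} We have
\[
\Lex V=\frac2N\sum_xu_h(x)\Delta u_h(x)+\frac1N\sum_{x,b}(\nabla_bu_h(x))^2,
\]
and the first sum is non-positive. By Plancherel's identity and \eqref{eq:heat},
\[
n^2\Lex V\le4n^2\sum_{b=\{x,y\}}(p_h(x)-p_h(y))^2\le4h^{-1}p_h(0)\le Cn^{-1/4}.
\]
Also $|\nabla_xV|\le C/N$ and $|\nabla_bV|\le C/(Nn\sqrt h)$. The martingale of $V$ thus has quadratic variation at most $C/(Nh)\le Cn^{-1/2}$ per unit time. Its increments over intervals of length at most $1$ in $[0,N]$ are $\prec n^{-1/4}$.

\emph{Step 2: the Glauber part.} Let $r=n^{-1/6}$, $t\in[r,N]$ and $v(x)=u_r(x)[t-r]$. Lemmas \ref{lem:Duh} and \ref{lem:ex}(iv) give, uniformly in $|A|\le R$,
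\[
\bar\sigma_A[t]=\frac1N\sum_x\prod_{y\in A}v(x+y)+O_\prec(n^{-1/6}).
\]
We apply this to $V$ and to $L^GV=2\sum_{z\ne0}p_{2h}(z)\,\overline{\sigma_z\phi_n}$. The terms with $z\in\Lambda$ have total weight $O(n^{-3/4})$. By \eqref{eq:heat}, $|v(x+y)-v(x)|\le C|y|/(n\sqrt r)$, so replacing every $v(x+y)$ by $v(x)$ costs at most $C\sqrt{h/r}=Cn^{-1/6}$. Therefore
\[
V[t]=\frac1N\sum_xv(x)^2+O_\prec(n^{-1/6}),\qquad L^GV[t]=\frac2N\sum_xv(x)F_n(v(x))+O_\prec(n^{-1/6}).
\]
By \eqref{eq:diss} and Jensen's inequality, $L^GV[t]\le-2\beta_0V[t]^2+O_\prec(n^{-1/6})$. For $t\le r$ we only use $|L^GV|\le C$.

\emph{Step 3: conclusion.} Put $\varepsilon=n^{-1/7}$. W.o.p., for all $s\le t\le N$ with $t-s\le1$,
\[
V[t]-V[s]\le\varepsilon-2\beta_0\int_s^tV[s']^2\,ds' .
\]
In particular $V\ge V[i+1]-\varepsilon$ on $[i,i+1]$, and so
\[
V[i+1]\le V[i]+\varepsilon-2\beta_0(V[i+1]-\varepsilon)_+^2 .
\]
Since $2/15<1/7$, this forces $V[i+1]\le\max\{V[i]-\varepsilon,\frac12n^{-1/15}\}$. Thus
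\[
V[t]\le\max\big\{V[0]-\varepsilon\lfloor t\rfloor,\tfrac12n^{-1/15}\big\}+\varepsilon .
\]
As $V[0]\le1$, both claims follow.
\end{proof}

\subsection{Correlations of all orders}

Define
\[
\delta=n^{-1/(30dR)},\qquad t_0=\delta^2 .
\]
The point of the next result is that the exponent of $\delta$ grows linearly with the degree.

\begin{proposition}\label{prop:corr}
Fix $K,k\ge1$ and start from a configuration in $\cG_K$. Uniformly in $|A|=k$, in $\xi$ and in $t\in[t_0,N]$,
\[
|\E\,\sigma_A[t]|\le C\delta^k,\qquad \av{\sigma_A}_\xi[t]\prec\delta^k+N^{-1/2}.
\]
\end{proposition}

\begin{proof}
Let $r=\delta^R=n^{-1/(30d)}$. We first show that
\begin{equation}\label{eq:rep}
|S_r\sigma_A|\le C\delta^k\qquad\text{on }\cG_{K+1}.
\end{equation}
Let $\zeta,\zeta'$ be two independent copies of the pure exclusion process at time $r/2$, started from the same configuration in $\cG_{K+1}$. Let $\zeta\zeta'$ be their pointwise product. By Jensen's inequality and Lemma \ref{lem:ex}(i),
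\[
|S_r\sigma_A|^2\le\sum_{|B|=k}p_{r/2}(A,B)\,(S_{r/2}\sigma_B)^2\le C(Nr^{d/2})^{-k}\binom Nk\,\E\,\Theta_k(\zeta\zeta').
\]
Condition on $\zeta'$ and apply Lemma \ref{lem:Duh} with $L^G=0$, $f=\sigma_0$ and $H=\zeta'$. This gives
\[
m(\zeta\zeta')=\frac1N\sum_x\zeta'_x\,u_{r/2}(x)+M .
\]
Since $r/2\ge h$, the first term is at most $V^{1/2}$ in modulus. Hence $\|m(\zeta\zeta')\|_{L^k}\le Cn^{-1/30}$. By \eqref{eq:Theta},
\[
|S_r\sigma_A|\le C\big(r^{-d/4}n^{-1/60}\big)^k=Cn^{-k/120},
\]
and \eqref{eq:rep} follows because $dR\ge4$.

Now let $\rho_k(t)=\max_{|A|=k}|\E\,\sigma_A[t]|\le1$. Take expectations in Duhamel's formula for $\sigma_A$ on $[t-r,t]$. By Lemma \ref{lem:V}, \eqref{eq:rep} and \eqref{eq:LG},
\[
\rho_k(t)\le C\delta^k+Cr\max_{|j-k|\le R}\ \sup_{[t-r,t]}\rho_j,\qquad r\le t\le N .
\]
We iterate $k$ times, which is allowed since $kr\le t_0$. The $i$-th term is at most $Cr^i\delta^{k-iR}=C\delta^k$, and the remainder is at most $Cr^k\le C\delta^k$. This proves the first bound.

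By Lemma \ref{lem:Duh}, the quantities $\max_{|A|=k}\max_\xi|\av{\sigma_A}_\xi[t]|$ satisfy the same recursion w.o.p., with an additional term $n^\epsilon N^{-1/2}$. The same iteration gives the second bound.
\end{proof}

\section{Decoupling of slow and fast modes}\label{sec:dec}

\subsection{Observables of odd degree}

\begin{proposition}\label{prop:dec}
Fix $k_0$ and start from a configuration in $\cG_1$. Uniformly in $t\in[t_*,N]$ and in the sets $A$ of odd cardinality at most $k_0$,
\begin{align}
\bar\sigma_A[t]&\prec\delta^2\,|m[t]|+N^{-1/2}&&\text{if }|A|\ge3,\label{eq:slave}\\
\av{\sigma_A}_\xi[t]&\prec N^{-1/2}&&\text{for all }\xi\ne0.\label{eq:modes}
\end{align}
\end{proposition}

\begin{proof}
Enlarge $k_0$ so that $k_0\ge R$ and $\delta^{k_0}\le N^{-1/2}$. Fix a small $\epsilon>0$. All inequalities below hold w.o.p., and all degrees are odd.

\emph{Step 1: a contraction.} Let $\rho_k(t)=\max_{|A|=k}|\bar\sigma_A[t]|$, so that $\rho_1=|m|$. For $t\in[t_0,N]$, apply Lemma \ref{lem:Duh} to $Q\sigma_A=\sigma_A-\Theta_k$ with $r=\min\{\ell,t-t_0\}$. The first term on the right of \eqref{eq:Duh} is at most $Ce^{-\ell}$ if $r=\ell$, and at most $2\rho_k(t_0)$ otherwise. By Lemma \ref{lem:G},
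\begin{align*}
\rho_k(t)\le{}&|\Theta_k[t]|+2\rho_k(t_0)\mathbf 1_{t<t_0+\ell}+n^\epsilon N^{-1/2}\\
&+C\sup_{[t-r,t]}\Big(\max_{k<j\le k+R}\rho_j+n^{-1/2}\max_{j\le k}\rho_j\Big).
\end{align*}
Proposition \ref{prop:corr} gives $\rho_j\prec N^{-1/2}$ for $j>k_0$. It also gives $m\prec\delta$, so $\Theta_k\prec\delta^2|m|$ for $k\ge3$ by \eqref{eq:Theta}.

Choose a constant $\omega\in(0,1)$ with $C\omega^2\le1/4$, and let $\rho_*=\max_{3\le k\le k_0}\omega^{-k}\rho_k$. For $k<j\le k_0$ we have $C\omega^{-k}\rho_j\le\rho_*/4$. Therefore
\begin{equation}\label{eq:contr}
\rho_*(t)\le\frac12\sup_{[t-r,t]}\rho_*+Cn^\epsilon\Big(\delta^2\sup_{[t-r,t]}|m|+N^{-1/2}\Big)+2\rho_*(t_0)\mathbf 1_{t<t_0+\ell}.
\end{equation}
Put $w=2\ell^2$. Iterating $\lceil\ell\rceil$ times yields, for $t\ge2w$,
\begin{equation}\label{eq:window}
\rho_*(t)\le Cn^\epsilon\Big(\delta^2\sup_{[t-w,t]}|m|+N^{-1/2}\Big).
\end{equation}

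For $\xi\ne0$ we have $\av{\Theta_k}_\xi=0$. Repeat the argument with $\av{\sigma_A}_\xi$ in place of $\bar\sigma_A$, now including $k=1$ in the maximum that defines $\rho_*$. The terms involving $m$ disappear and we obtain \eqref{eq:modes}.

\emph{Step 2: removing the supremum.} Since $|\bar\phi_n|\le Cn^{-1/2}|m|+C\rho_*$, Lemma \ref{lem:Duh} gives
\begin{equation}\label{eq:incr}
|m[t]-m[s]|\le C\int_s^t\big(n^{-1/2}|m|+\rho_*\big)+n^\epsilon N^{-1/2},\qquad 0\le t-s\le t_* .
\end{equation}
For $t\ge t_*$, let $U_i=\sup_{[t-iw,t]}|m|$. By \eqref{eq:window} and \eqref{eq:incr}, for $1\le i\le k_0$,
\[
U_i\le|m[t]|+\delta\,U_{i+1}+n^{2\epsilon}N^{-1/2}.
\]
As $\delta^{k_0}\le N^{-1/2}$, we get $U_1\le2|m[t]|+3n^{2\epsilon}N^{-1/2}$. Inserting this in \eqref{eq:window} proves \eqref{eq:slave}.
\end{proof}

\subsection{The initial layer}

The next result is needed only for Theorem \ref{thm:main}(i).

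\begin{proposition}\label{prop:layer}
If $H(\mu_n|\nu)=O(\sqrt N)$, then $\mu_n(\cG_1)\to1$, and $N^{1/4}\sup_{t\le t_*}|m[t]-m[0]|\to0$ in probability.
\end{proposition}

\begin{proof}
Fix a small $\epsilon>0$ and a large $k_1$. We claim that, with $\mu_n$-probability tending to one,
\begin{equation}\label{eq:init}
|\bar\sigma_A|\le n^\epsilon N^{-1/4},\qquad |S_{t_0}\sigma_A|\le\big(n^\epsilon t_0^{-d/4}N^{-1/4}\big)^{|A|}\qquad\text{for }1\le|A|\le k_1 .
\end{equation}
Under $\nu$ each inequality fails with probability at most $\exp(-n^{2\epsilon}\sqrt N/C)$. For the first, this is the bounded differences inequality. For the second, we use the hypercontractive bound $\nu(|g|>x\|g\|_{L^2(\nu)})\le C\exp(-x^{2/k}/C)$, valid for $g$ of degree $k$ \cite[Theorem 9.23]{OD}, together with
\[
\|S_{t_0}\sigma_A\|^2_{L^2(\nu)}=p_{2t_0}(A,A)\le C(Nt_0^{d/2})^{-|A|}.
\]
The claim follows from a union bound and the entropy inequality \cite[Appendix 1]{KL}
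\[
\mu_n(E)\le\frac{\log2+H(\mu_n|\nu)}{\log(1+1/\nu(E))}.
\]

Start from a configuration satisfying \eqref{eq:init}. It belongs to $\cG_1$, by the formula for $V$. We keep the notation of the previous proof and put $\rho^+_k=\sup_{[0,t_0]}\max_{j\le k}\rho_j$. Lemma \ref{lem:Duh} with $r=t$ gives, w.o.p.,
\[
\rho^+_k\le2n^\epsilon N^{-1/4}+Ct_0\,\rho^+_{k+R},\qquad k\le k_1 .
\]
If $k_1$ is large enough, a bounded number of iterations yields $\rho^+_{k_0+R}\le Cn^\epsilon N^{-1/4}$. Use Lemma \ref{lem:Duh} once more, with the second bound in \eqref{eq:init} for $|A|\ge3$. Since $t_0=\delta^2$ and $t_0^{-d/4}\le n^{1/240}$, we get
\[
\rho_*(t_0)+\sup_{t\le t_0}|m[t]-m[0]|\le Cn^\epsilon\delta^2N^{-1/4}.
\]
Let $U=\sup_{[t_0,t_*]}|m|$. Taking the supremum in \eqref{eq:contr} gives $\rho_*\le Cn^\epsilon\delta^2(U+N^{-1/4})$ on $[t_0,t_*]$. By \eqref{eq:incr},
\[
\sup_{t\in[t_0,t_*]}|m[t]-m[t_0]|\le Ct_*n^\epsilon\delta^2\,(U+N^{-1/4}).
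\]
This implies $U\le Cn^\epsilon N^{-1/4}$, and then the right-hand side is $o(N^{-1/4})$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

\subsection{Control of the corrector}

Recall the notation of Section \ref{sec:corr}. The $f_j$ and $\Psi$ are odd, translation invariant polynomials of bounded degree. They have bounded norm by Lemma \ref{lem:ex}(i). A translation invariant polynomial that is homogeneous of degree one is a multiple of $m$, and $Gm=0$. So each $Gf_j$ only has monomials of degree at least $3$.

It follows that $\pi_3(f_j)=\pi_3(\cD Gf_{j-1})=O(n^{-1/2})$ for $j\ge1$, while $\pi_3(f_0)\to-\beta$. By \eqref{eq:Theta}, equation \eqref{eq:closed} becomes
\begin{equation}\label{eq:drift}
L_n(m+\Psi)=b_nm-(\beta+o(1))m^3+O\big(|m|^5+|m|/N\big)+f_J .
\end{equation}
Let $\Gamma(f)=n^2\sum_b(\nabla_bf)^2+\sum_x(\tau_xc_n)(\nabla_xf)^2$. This is the rate of the quadratic variation of the martingale associated with $f$.

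\begin{lemma}\label{lem:Psi}
Start from a configuration in $\cG_1$. Uniformly in $t\in[t_*,N]$,
\[
\Psi[t]\prec\delta^2|m[t]|+N^{-1/2},\qquad \Gamma(\Psi)[t]\prec\delta/N,\qquad N\,\Gamma(m)[t]=D+o(1)+O_\prec(\delta).
\]
Moreover, for each $T>0$ and uniformly in the initial configuration,
\[
N^{1/4}\sup_{t_*\le t\le T\sqrt N}\Big|\int_{t_*}^tf_J[s]\,ds\Big|\to0\quad\text{in probability.}
\]
\end{lemma}

\begin{proof}
A translation invariant $g$ equals $\sum_A\hat g(A)\bar\sigma_A$. The first bound thus follows from \eqref{eq:slave}. If $g$ has bounded degree, Proposition \ref{prop:corr} also gives
\begin{equation}\label{eq:mean}
g[t]=\nu(g)+O_\prec(\delta\|g\|).
\end{equation}
Since $N\Gamma(m)=4\bar c_n$, this proves the third bound.

\emph{The quadratic variation.} By translation invariance and Lemma \ref{lem:ex}(iii),
\[
\|\nabla_x\Psi\|\le\frac CN,\qquad \|\nabla_b\Psi\|\le\frac{\fg(\Psi)}N\le\frac{C\log n}{nN}.
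\]
Hence $\|\Gamma(\Psi)\|\le C\ell/N$. In view of \eqref{eq:mean}, it remains to bound $\nu(\Gamma(\Psi))$. Its exclusion part equals $2\nu(\Psi\sum_{j<J}Qf_j)$, and its Glauber part is at most $C\sum_A|A|\hat\Psi(A)^2$. Both are bounded by $C\max_A|\hat\Psi(A)|$. If $z$ is the difference of two points of $A$, then Lemma \ref{lem:ex}(ii) gives
\[
N|\hat\Psi(A)|=\sum_x|\hat\Psi(A+x)|\le|A|\,\fp_z(\Psi)\le C\epsilon_n .
\]
Thus $\nu(\Gamma(\Psi))\le C\epsilon_n/N\le\delta/N$.

\emph{The remainder.} Introduce the weighted norm $\|g\|_\delta=\sum_A\delta^{|A|}|\hat g(A)|$. By Lemma \ref{lem:G}, and since $\delta^{R+2}\ge n^{-1/2}$,
\[
\|L^GG\sigma_A\|_\delta\le C\delta^{|A|+2}+Cn^{-1/2}\delta^{|A|-R}\le C\delta^{|A|+2}.
\]
Therefore $\|f_J\|_\delta\le C\delta^{2J}=C/N$. By Proposition \ref{prop:corr}, starting from $\cG_2$ and for $t\in[t_0,N]$,
\begin{equation}\label{eq:fJ}
|\E f_J[t]|\le C/N,\qquad f_J[t]\prec N^{-1/2}.
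\end{equation}
Cut $[t_*,T\sqrt N]$ into blocks of length $t_0$. Let $I_i$ be the integral of $f_J$ over the $i$-th block, and let $I_i'$ be its conditional expectation given the past up to time $t_0$ before that block starts. By Lemma \ref{lem:V}, the Markov property and \eqref{eq:fJ}, w.o.p.\ $|I_i'|\le Ct_0/N$ for all $i$. So $\sum_i|I_i'|\le CTN^{-1/2}$.

The variables $I_i-I_i'$ form a martingale difference sequence along even $i$, and another along odd $i$. Their second moments are at most $n^\epsilon t_0^2/N$. By Doob's inequality, the maximum of their partial sums has second moment at most $CTn^\epsilon t_0N^{-1/2}=o(N^{-1/2})$. Finally, an incomplete block contributes $O_\prec(t_0N^{-1/2})$.
\end{proof}

\subsection{Conclusion of the proof}

The passage to the limit rests on a deterministic statement.

\begin{lemma}\label{lem:ode}
Let $w$ be continuous with $w(0)=0$, and let $y\in[-\infty,\infty]$. There is a unique continuous $x:(0,\infty)\to\R$ with $x(0+)=y$ and $dx=(\lambda x-\beta x^3)dt+dw$.

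Suppose that $y_n\to y$, that c\`adl\`ag paths $w_n$ with $w_n(0)=0$ converge to $w$ locally uniformly, and that
\[
x_n(t)=y_n+\int_0^t(\lambda x_n-\beta x_n^3+E_n)\,ds+w_n(t),\qquad |E_n|\le\varepsilon_n(1+|x_n|^3),
\]
with $\varepsilon_n\to0$. Then $x_n\to x$ locally uniformly on $(0,\infty)$, and on $[0,\infty)$ if $y$ is finite.
\end{lemma}

\begin{proof}
Work on $[0,T]$. The function $z_n=x_n-w_n$ is absolutely continuous. There is $K$ such that, for large $n$, $\frac d{dt}z_n^{-2}\in[\beta,4\beta]$ whenever $|z_n|\ge K$. Hence
\[
|z_n(t)|\le\max\big\{K,\min\{|y_n|,(\beta t)^{-1/2}\}\big\}.
\]
Also $|z_n(t)|\ge(y_n^{-2}+4\beta t)^{-1/2}$, with no change of sign, as long as the right-hand side exceeds $K$. By the Arzel\`a--Ascoli theorem the sequence $(x_n)$ is relatively compact in the stated topology, and its limit points are solutions with $x(0+)=y$. This also proves existence.

Uniqueness is standard for finite $y$. If $y=\pm\infty$, every solution satisfies $\frac d{dt}(x-w)^{-2}\to2\beta$ as $t\to0$, so $x(t)\sim\pm(2\beta t)^{-1/2}$. The difference $e$ of two solutions $x,\tilde x$ obeys $\dot e=e\,(\lambda-\beta(x^2+x\tilde x+\tilde x^2))$, and the bracket is at most $-1/t$ for small $t$. Thus $|e(t)|\le(s/t)|e(s)|\le C\sqrt s/t$ for small $s<t$. Letting $s\to0$ gives $e=0$.
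\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose first that $\mu_n(\cG_1)\to1$, and let $t_n\in[t_*,n^{1/6}]$. Define
\[
\tilde Y_t=N^{1/4}m[t_n+\sqrt N\,t],\qquad Z_t=N^{1/4}(m+\Psi)[t_n+\sqrt N\,t].
\]
On any interval $[0,T]$, with probability tending to one, Lemma \ref{lem:Psi} and Proposition \ref{prop:corr} give $|Z-\tilde Y|\le\delta(1+|\tilde Y|)$ and $m=o(1)$. By \eqref{eq:drift},
\begin{equation}\label{eq:Z}
Z_t=Z_0+\int_0^t\Big\{\big(\sqrt N\,b_n+o(1)\big)\tilde Y_s-(\beta+o(1))\tilde Y_s^3\Big\}ds+W^n_t .
\end{equation}
Here the $o(1)$ terms are uniform, and $W^n$ is the rescaled sum of the martingale of $m$, the martingale of $\Psi$ and the integral of $f_J$.

The last two contributions vanish locally uniformly in probability, by Lemma \ref{lem:Psi} and Doob's inequality. The first has jumps $O(N^{-3/4})$, and its predictable variation converges to $Dt$ in probability. This convergence also holds conditionally on the past up to time $t_n$. By the martingale central limit theorem \cite[Section VIII.3]{JS}, $W^n$ converges to $\sqrt D\,B$, where $B$ is a Brownian motion independent of the limit of $Z_0$.

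If $\sqrt N\,b_n\to\lambda$, the integrand in \eqref{eq:Z} is $\lambda Z-\beta Z^3+o(1)(1+|Z|^3)$. Skorohod's representation theorem and Lemma \ref{lem:ode} then show the following. If the law of $\tilde Y_0$ converges to $\alpha$ on $[-\infty,\infty]$, then $\tilde Y$ converges to $\Q_\alpha$ in $D((0,\infty),\R)$. The convergence holds in $D([0,\infty),\R)$ if $\alpha(\R)=1$.

\emph{Proof of (i).} Take $t_n=t_*$ and use Proposition \ref{prop:layer}.

\emph{Proof of (ii).} By Lemma \ref{lem:V}, $\sigma(n^{1/6})\in\cG_1$ w.o.p. Restart the process at that time and take $t_n=n^{1/6}$.

\emph{Proof of (iii).} By (ii) and stationarity, every limit point is a stationary solution of \eqref{eq:SDE} on $(0,\infty)$. The stated density is the only invariant law of this diffusion. A time shift extends the convergence to $[0,\infty)$.

\emph{Proof of (iv).} Expand $H$ in a Fourier series, restart at time $n^{1/6}$ and apply \eqref{eq:modes} with $A=\{0\}$. The frequencies in $n\Z^d\setminus\{0\}$ have total weight smaller than any power of $n^{-1}$. The difference in (iv) is therefore $\prec N^{-1/4}$ on $[s_n,T]$. It is always at most $CN^{1/4}$, and $s_nN^{1/4}\to0$, which gives the $L^1$ statement.

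\emph{The case $\lambda_n:=\sqrt N\,b_n\to-\infty$.} Restart as in (ii) and fix $\eta>0$. When $|Z|\ge\eta$, the integrand in \eqref{eq:Z} has the sign of $-Z$ and modulus at least $\frac12(|\lambda_n||Z|+\beta|Z|^3)$. As in Lemma \ref{lem:ode}, $\sup_{[s/2,T]}|Z|$ is then tight. Hence, with probability tending to one, $|Z|$ cannot stay above $\eta$ during a time $|\lambda_n|^{-1/2}$ within $[s/2,T]$. Nor can it rise from $\eta$ to $2\eta$ in such a time, because $W^n$ converges to a continuous process. So $\sup_{[s,T]}|Z|\le2\eta$ with probability tending to one, and the same holds for $\tilde Y$ with $3\eta$.
\end{proof}

\section{The fast modes}\label{sec:fast}

We prove Theorem \ref{thm:fast}. By Lemma \ref{lem:V}, we may use Propositions \ref{prop:corr} and \ref{prop:dec} at all times in $[2n^{1/6},N]$.

Let $H$ be real and smooth with mean zero. We identify it with its restriction to the lattice, after subtracting the negligible lattice average. Put $H_s=p_s*H$. Let $\lambda_\xi\ge16|\xi|^2$ be the eigenvalues of $-n^2\Delta$, where $\xi\in(-n/2,n/2]^d$. For $t>0$ and $t'=\sqrt N\,t$, formula \eqref{eq:Duh} with $f=\sigma_0$ and $r=\ell$ reads
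\begin{equation}\label{eq:y}
y^n_t(H)=O(\sqrt N e^{-\ell})+\sqrt N\int_0^\ell\av{\phi_n}_{H_s}[t'-s]\,ds+\sqrt N\,M .
\end{equation}

\subsection{Control of the drift}

The Fourier coefficients of $H$ are summable. To show that the integral term vanishes in probability, it is therefore enough to prove that, uniformly in $\xi\ne0$,
\begin{equation}\label{eq:driftfast}
\sqrt N\ \E\Big|\int_0^\ell e^{-\lambda_\xi s}\av{\phi_n}_\xi[t'-s]\,ds\Big|\to0 .
\end{equation}
Let $r=\delta^{2/d}$, and let $M_\xi(s)$ be the martingale term in \eqref{eq:Duh} for $\av{\phi_n}_\xi$ on $[s-r,s]$. By \eqref{eq:modes},
\[
\av{\phi_n}_\xi[s]=\av{S_r\phi_n}_\xi[s-r]+M_\xi(s)+O_\prec(rN^{-1/2}).
\]
By Lemma \ref{lem:ex}(iv) and \eqref{eq:heat}, the odd polynomial $S_r\phi_n-F_n(u_r(0))$ has norm at most $n^{-1/2}$. By \eqref{eq:modes} again, its contribution is $\prec n^{-1/2}N^{-1/2}$.

Next, Fourier inversion and \eqref{eq:modes} give
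\[
\max_x|u_r(x)-m|\prec N^{-1/2}\sum_{\xi\ne0}e^{-r\lambda_\xi}\le C\delta^{-1}N^{-1/2}.
\]
In particular $u_r(x)\prec\delta$. Since $|F_n'(u)|\le C(n^{-1/2}+u^2)$, we obtain
\[
\av{F_n(u_r(0))}_\xi=\av{F_n(u_r(0))-F_n(m)}_\xi\prec\delta^2\cdot\delta^{-1}N^{-1/2}.
\]
Thus $\av{\phi_n}_\xi[s]=M_\xi(s)+O_\prec((r+\delta)N^{-1/2})$. The variables $M_\xi(s)$ and $M_\xi(s')$ are orthogonal when $|s-s'|\ge r$, and have second moment at most $C\log n/N$. Their weighted time integral therefore has second moment at most $Cr\log n/N$. This proves \eqref{eq:driftfast}.

\subsection{Convergence of the martingale term}

The martingale $\sqrt N\,M$ in \eqref{eq:y} has jumps $O(N^{-1/2})$. Its predictable variation is
\[
\int_0^\ell\frac1N\Big\{n^2\sum_{b=\{x,y\}}(2-2\sigma_x\sigma_y)\big(H_s(x)-H_s(y)\big)^2+4\sum_x(\tau_xc_n)H_s(x)^2\Big\}[t'-s]\,ds .
\]
The deterministic weights in this formula have Fourier coefficients of total size $O(e^{-s})$. By Proposition \ref{prop:corr}, we may replace $\sigma_x\sigma_y$ by $0$ and $\tau_xc_n$ by $\nu(c_n)$, at a cost $O_\prec(\delta)$. The variation thus converges in probability to
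\[
\int_0^\infty\big(2\|\nabla e^{s\Delta}H\|_2^2+D\|e^{s\Delta}H\|_2^2\big)ds=(H,H)+\frac D2\big(H,(-\Delta)^{-1}H\big).
\]

The martingales attached to distinct times $t$ live on disjoint time intervals. Their covariation with the rescaled martingale of $m$ is $O(\ell^{1/2}N^{-1/4})$, by Cauchy--Schwarz. Apply the martingale central limit theorem, conditionally on the past up to time $2n^{1/6}$, to linear combinations of these martingales and of increments of the martingale of $m$. By linearity in $H$, this gives the Gaussian field of Theorem \ref{thm:fast}. It also shows that this field is independent of $B$ and of the limit of $Y^n_{s_n}$. These two objects determine the limit of $Y^n$, which completes the proof. \qed

\appendix
\section{The shift of the critical point}\label{app}

\begin{proof}[Proof of Proposition \ref{prop:bn}]
We have $\pi_1(f_0)=F_n'(0)$. Put $\chi_n(A)=\pi_1(L^G\sigma_A)$. By \eqref{eq:LG}, if $|A|\ge3$ and $\chi_n(A)\ne0$, then for some $x\in A$ all points of $A$ but at most one lie in $x+\Lambda$. In particular, two points of $A$ differ by an element of $\Lambda$. Since $Gf_j$ only has monomials of degree at least $3$, Lemma \ref{lem:ex}(ii) gives $\pi_1(f_{j+1})=O(\epsilon_n)$ for $j\ge0$. This is the first claim.

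Let now $d\ge3$, and let $X^1$ be the exclusion process with bond rate one. We have
\[
n^2\pi_1(f_{j+1})=\sum_{|A|\ge3}\hat f_j(A)\,I_n(A),\qquad I_n(A)=n^2\pi_1(L^GG\sigma_A).
\]
By Lemma \ref{lem:ex}(ii), for every fixed $K\ge1$ and uniformly in $A$,
\begin{equation}\label{eq:In}
I_n(A)=\int_0^K\E_A\,\chi_n(X^1_s)\,ds+O(K^{1-d/2})+o(1).
\end{equation}
Letting $n\to\infty$ and then $K\to\infty$ shows that $n^2\pi_1(f_1)$ converges to
\begin{equation}\label{eq:c}
\mathfrak c=\sum_{B\subset\Lambda,\ |B|\ge3}\hat\phi(B)\int_0^\infty\E_B\,\chi(X^1_s)\,ds .
\end{equation}
Here $X^1$ evolves on $\Z^d$, and $\phi$ and $\chi$ are built from the limiting rates $c$.

It remains to show that $n^2\pi_1(f_{j+1})\to0$ for $j\ge1$. Call a set $K'$-spread if it contains three points at mutual distances larger than $K'$. For such a set, $\chi_n(X^1_s)\ne0$ requires two of the three particles to come within a bounded distance of each other. So the integral in \eqref{eq:In} tends to $0$ as $K'\to\infty$, uniformly in $n$ and $A$.

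On the other hand, suppose that $|A'|\ge3$ and that all distances in $A'$ exceed $K'+\operatorname{diam}\Lambda$. Then all monomials of $L^G\sigma_{A'}$ are $K'$-spread, by \eqref{eq:LG}. By Lemma \ref{lem:ex}(ii), the other sets $A'$ carry a mass at most $C_{K'}\epsilon_n$ in $Gf_{j-1}$. Hence $f_j=L^GGf_{j-1}$ gives mass $o(1)$ to sets that are not $K'$-spread. Letting $n$, $K'$ and $K$ tend to infinity, in this order, concludes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
For the rates \eqref{eq:DFL} at $\gamma=1/2$,
\[
\phi=a\Big[-2\sigma_0+\frac1d\sum_i(\sigma_{\be_i}+\sigma_{-\be_i})-\frac1{2d}\sum_i\sigma_{-\be_i}\sigma_0\sigma_{\be_i}\Big].
\]
For $|A|=3$, let $e(A)$ be the number of bonds contained in $A$. Let $s(A)$ be $1$ if $A$ consists of three consecutive aligned sites, and $0$ otherwise. Then \eqref{eq:LG} gives $\chi(A)=\frac a{2d}(4e(A)-s(A))$. For $d\ge3$ it follows that $\mathfrak c=-a^2\kappa_d$, where
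\begin{equation}\label{eq:kappa}
\kappa_d=\frac1{4d}\int_0^\infty\E_{\{-\be_1,0,\be_1\}}\big[4e(X^1_t)-s(X^1_t)\big]\,dt .
\end{equation}
This constant is finite by transience, and positive because $e\ge2s$.

For $\gamma=\frac12(1-\theta/\sqrt N)$ we have $\sqrt N\,F_n'(0)=-2a\theta$. By Proposition \ref{prop:bn}, $\sqrt N\,b_n$ tends to $-2a\theta$ if $d\le3$, to $-2a\theta-a^2\kappa_4$ if $d=4$, and to $-\infty$ if $d\ge5$. Theorem \ref{thm:main} gives (a)--(c).

Finally, $b_n-a(4\gamma-2)$ is a polynomial in $\gamma$ of bounded degree which is $O(\epsilon_n)$ on $[0,1]$. Its derivative is therefore also $O(\epsilon_n)$. So $b_n$ has a unique zero $\gamma_c(n)=1/2+O(\epsilon_n)$ in $[0,1]$, and $\sqrt N\,b_n\to-2a\theta$ when $\gamma=\gamma_c(n)-\theta/(2\sqrt N)$. The expansion of $\gamma_c(n)$ follows from Proposition \ref{prop:bn}.
\end{proof}

\end{document}
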